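\documentclass[10pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\EG}{E_{\rm G}}
\newcommand{\RG}{R_{\rm G}}
\newcommand{\Rsp}{R_{\rm sp}}
\newcommand{\EBZ}{E_{\rm BZ}}
\newcommand{\RBZ}{R_{\rm BZ}}

\begin{document}

\title{Interleaved Concatenated Codes Beyond the Blokh--Zyablov Error Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Polar codes concatenated with interleaved Reed--Solomon codes are known to achieve capacity with frame error probability $2^{-N^{1-\eps}}$ at length $N$. At a fixed rate, the best error exponent known for efficient decoding on general channels is that of Blokh and Zyablov. We improve on this exponent for every nontrivial binary-input memoryless symmetric channel and at every rate between zero and capacity. Encoding and decoding take time $O(N^{1+\tau})$, for any $\tau>0$. Below a positive rate that depends on the channel, the new exponent equals Gallager's expurgated exponent, the best known with no limit on complexity. Near capacity, the Blokh--Zyablov exponent is one quarter of the optimal one. A second version of our scheme raises this fraction to $0.383$ and runs in linear time. Attaining Gallager's exponent efficiently at all rates remains open.
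\end{abstract}

\section{Introduction}
\label{sec:intro}

Polar codes achieve the capacity $C$ of binary-input memoryless symmetric (BMS) channels at low complexity \cite{Arikan}, but their frame error probability (FEP) at length $N$ is only about $2^{-\sqrt N}$ \cite{AT}. Following \cite{BJE}, Mahdavifar, El-Khamy, Lee and Kang \cite{MELK} protected the inputs of many short polar codes with interleaved Reed--Solomon (RS) codes. They proved that this achieves capacity with FEP at most $2^{-N^{1-\eps}}$ for any $\eps>0$. They also proposed giving each outer code its own rate and alternating between inner and outer decoding. This paper studies how fast the FEP of such a layered scheme can be made to decay.

Two lines of work already go beyond the bound of \cite{MELK}. The first lets the gap to capacity vanish polynomially \cite{BGS,GRY,WD}. There, large-kernel polar codes have gap $N^{-\rho}$ and FEP $\exp(-N^{\pi})$ whenever $\pi+2\rho<1$ \cite{WD}. The second fixes a rate $R<C$ and obtains FEP $2^{-NE}$ with $E>0$. Forney did this in polynomial time \cite{Forney}. Blokh and Zyablov used multilevel concatenation to reach a larger exponent $\EBZ(R)$ \cite{BZ}, and both exponents were later approached in linear time \cite{GI05,BZem,WL}. To our knowledge, $\EBZ$ has remained the best exponent for polynomial-time decoding on general BMS channels. It is well below the exponent $\EG(R)$ that Gallager proved for maximum-likelihood (ML) decoding \cite{Gallager}. (Special channels can be easier: on the erasure channel, ML decoding is Gaussian elimination.)

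Our first result, Theorem~\ref{thm:all}, is an exponent $E^*(R)$ that is approached in time $O(N^{1+\tau})$ and satisfies
\[
E^*(R)>\EBZ(R)\quad\text{for all }0<R<C .
\]
Moreover, $E^*(R)=\EG(R)$ on an interval of low rates. The decoder passes lists between the inner and outer codes and makes no decision until the last layer is finished. Each layer is then governed by the sphere-packing exponent of the inner code. A random precoder makes the final decision reliable.

Our second result, Theorem~\ref{thm:cap}, concerns a rate $C-\delta$ with $\delta$ small. The optimal FEP is then about $\exp(-N\delta^2/2V)$, where $V$ is the channel dispersion, and $\EBZ$ gives one quarter of this exponent. We obtain the fraction $0.383$ in linear time. The gain comes from inner codes much shorter than $1/\delta^2$, whose unpolarized inputs behave like erasure channels.

Several ingredients are borrowed. Layer-by-layer list decoding was developed for worst-case errors by Guruswami and Rudra \cite{GR09}. Independent random inner codes, and their analysis under ML decoding, are due to Thommesen \cite{Th83,Th87}. Guruswami and Indyk \cite{GI04} used list decoding to correct up to half the Gilbert--Varshamov distance at low rates, and our low-rate statement is an analogue for error exponents. Short inner codes are known to beat the Blokh--Zyablov bound on minimum distance \cite{KTV}. Exponents and dispersions of polar codes with random outer codes, which are not efficiently decodable, are studied in \cite{GB}. The constant behind $0.383$ appears in the study of RS kernels by Pfister and Urbanke \cite{PU}.

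Section~\ref{sec:back} reviews the classical exponents and random kernels. Section~\ref{sec:code} constructs the codes, and Section~\ref{sec:dec} describes their decoders. The two theorems are proved in Section~\ref{sec:limits}. Section~\ref{sec:num} evaluates the bounds on an example, and Section~\ref{sec:end} states what remains open.

\section{Classical exponents and random kernels}
\label{sec:back}

Throughout, $W$ is a BMS channel with finite output alphabet and capacity $0<C<1$. Its Bhattacharyya parameter $Z=\sum_y\sqrt{W(y|0)W(y|1)}$ lies in $(0,1)$. We write $\log$ for $\log_2$. The information density
\[
\imath(x;y)=\log\frac{2W(y|x)}{W(y|0)+W(y|1)}
\]
is extended to vectors by summation. On one channel use it has mean $C$ and variance $V>0$.

All algorithms are deterministic and are given a description of the code. Operations on $O(\log N)$-bit words and on log-likelihoods have unit cost. Constants in running times may depend on every parameter except $N$.

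For $\rho>0$, let
\[
E_0(\rho)=-\log\sum_y\Bigl(\tfrac12\sum_{x}W(y|x)^{\frac1{1+\rho}}\Bigr)^{1+\rho},
\]
\[
\Gamma(\rho)=\begin{cases}E_0(\rho),&\rho\le1,\\[2pt]
-\rho\log\frac{1+Z^{1/\rho}}2,&\rho>1.\end{cases}
\]
Gallager's exponent, which combines the random-coding and expurgated bounds, and the sphere-packing exponent are
\begin{align*}
\EG(R)&=\sup_{\rho>0}\,[\Gamma(\rho)-\rho R],\\
E_{\rm sp}(R)&=\sup_{\rho>0}\,[E_0(\rho)-\rho R].
\end{align*}
We use the following standard facts \cite[Ch.~5]{Gallager}. Both $\Gamma$ and $E_0$ are strictly increasing and at most $C\rho$. As $\rho\to\infty$,
\begin{equation}\label{eq:limits}
\Gamma(\rho)\to E_\infty:=-\tfrac12\log Z,\qquad E_0(\rho)\to2E_\infty .
\end{equation}
We have $\EG\le E_{\rm sp}$, with equality near capacity, and
\begin{equation}\label{eq:nearcap}
\EG(C-\delta)\ln2=(1+o(1))\,\delta^2/(2V)\qquad(\delta\to0).
\end{equation}
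There is also $c_W>0$ such that, for $0<\delta\le C$,
\begin{equation}\label{eq:quad}
\max_{0<\rho\le1}\,[E_0(\rho)-\rho(C-\delta)]\ln2\ge c_W\delta^2 .
\end{equation}

It is convenient to work with the inverse functions
\[
\RG(e)=\sup_{\rho>0}\frac{\Gamma(\rho)-e}{\rho},\qquad
\Rsp(e)=\sup_{\rho>0}\frac{E_0(\rho)-e}{\rho}.
\]
For $e>0$ they are convex, continuous and nonincreasing, and $0\le\RG\le\Rsp\le C$. By \eqref{eq:limits}, $\RG(e)>0$ exactly when $e<E_\infty$, and $\Rsp(e)>0$ exactly when $e<2E_\infty$.

The Blokh--Zyablov exponent $\EBZ$ \cite{BZ,WL} is the inverse of
\begin{align}
\RBZ(E)&=\max_{0\le r<C}\int_0^r\Bigl(1-\frac{E}{\EG(x)}\Bigr)dx\notag\\
&=\int_0^1\RG(E/u)\,du,\qquad 0<E<E_\infty.\label{eq:BZ}
\end{align}
Both expressions are the area of $\{(x,u)\in[0,C]\times[0,1]:u\EG(x)>E\}$. By \eqref{eq:nearcap}, \eqref{eq:quad} and dominated convergence,
\[
C-\RBZ(E)\sim\sqrt{2VE\ln2}\int_0^1u^{-1/2}\,du\qquad(E\to0).
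\]
Therefore
\begin{equation}\label{eq:quarter}
\EBZ(C-\delta)\ln2=\bigl(\tfrac14+o(1)\bigr)\,\delta^2/(2V).
\end{equation}

Our inner codes are generated by random matrices. Suppose that $vG$ is sent, where $G$ is a binary $k\times n$ matrix. The \emph{rank} of a vector $v'\in\F_2^k$ is the number of $v''\in\F_2^k$, including $v'$ itself, such that $v''G$ is at least as likely as $v'G$ given the output. The next lemma collects standard estimates. The use of linear independence in part (b) is from \cite{ZP}.

\begin{lemma}\label{lem:inner}
(a) Let $\pi(y)$ be the probability that a uniform $X\in\F_2^n$ has $W^n(y|X)\ge W^n(y|0)$. If $Y$ is the output for input $0$, then $\Ex\,\pi(Y)^\rho\le2^{-nE_0(\rho)}$ for all $\rho>0$.

In (b) and (c), $G$ is uniformly random and $Y$ is the output for input $vG$.

(b) For an integer $\lambda\ge0$ and $0<\rho\le\lambda+1$, the rank of $v$ exceeds $2^\lambda$ with probability at most $2^{\rho k-nE_0(\rho)}$.

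(c) The probability that $\imath(v'G;Y)>k+z$ for some $v'\ne v$ is at most $2^{-z}$.
\end{lemma}
\begin{IEEEproof}
Put $s=1/(1+\rho)$ and $a(y)=\frac12\sum_xW(y|x)^s$. Markov's inequality gives $\pi(y)\le\prod_i a(y_i)W(y_i|0)^{-s}$. Hence
\[
\Ex\,\pi(Y)^\rho\le\Bigl(\sum_yW(y|0)^sa(y)^\rho\Bigr)^n .
\]
By the symmetry of $W$, the sum equals $\sum_ya(y)^{1+\rho}$. This proves (a).

For (b) and (c), symmetry lets us take $v=0$, so that $Y$ is independent of $G$. Any $2^\lambda$ nonzero vectors include $\lambda+1$ linearly independent ones, whose images under $G$ are independent and uniform. Given $Y=y$, the event in (b) therefore has probability at most
\[
\min\{1,(2^k\pi(y))^{\lambda+1}\}\le(2^k\pi(y))^\rho ,
\]
and (a) applies. Finally, $\Ex\,2^{\imath(X;y)}=1$ for uniform $X$. Part (c) follows from Markov's inequality and a union bound.
\end{IEEEproof}

\section{Proposed layered concatenated code}
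\label{sec:code}

We first describe the layers and the interleaver, and then construct two kinds of outer code.

\subsection{Layers and interleaver}

There are $m$ inner blocks of length $n$. Fix cut points $0=k_0<k_1<\dots<k_T\le n$. The input of block $i$ is $u_i=(u_{i,1},\dots,u_{i,T})$, where the symbol $u_{i,j}$ has $k_j-k_{j-1}$ bits. The block is sent as $u_iG_i$, where $G_1,\dots,G_m$ are independent uniform binary $k_T\times n$ matrices. Thus Ar\i kan's transform is replaced by one step with a large random kernel.

\emph{Layer} $j$ is the word $(u_{1,j},\dots,u_{m,j})$. As in \cite{MELK}, each layer has its own outer code. The layers are decoded in the order $T,T-1,\dots,1$. Once those above $j$ are known, block $i$ is a known translate of a word generated by the first $k_j$ rows of $G_i$. Lemma~\ref{lem:inner} then applies with $k=k_j$ to the \emph{remaining input} $(u_{i,1},\dots,u_{i,j})$.

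Within a layer, symbols are spread over short codewords by an expander graph, following Alon, Edmonds and Luby \cite{AEL}.

\begin{lemma}\label{lem:graph}
Let $\eps,\eta\in(0,1)$, and let $d\ge4/(\eps^2\eta)$ be an integer. For every large $m$ there is a $d$-regular bipartite multigraph, with $m$ vertices on each side, that has the following property. For any function $f$ from the right vertices to $[0,2]$, with mean $\bar f$, at most $\eta m$ left vertices have a neighbor average above $\bar f+\eps$.
\end{lemma}
\begin{IEEEproof}
By \cite{MSS}, there is such a multigraph whose biadjacency matrix has second singular value at most $2\sqrt{d-1}$. The squared deviations of the neighbor averages from $\bar f$ then sum to at most $(4/d)\sum_i(f(i)-\bar f)^2\le4m/d$. Apply Markov's inequality.
\end{IEEEproof}

\subsection{Outer codes for list recovery}

An $\F_2$-linear code in $(\F_2^b)^m$ is \emph{$(\alpha,\ell,L)$-list recoverable} if the following holds. Whenever each position is given a list of at most $\ell$ symbols, at most $L$ codewords miss $\alpha m$ or fewer of the lists. List recovery is the task of finding the messages of these codewords.

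We use folded RS codes \cite{GR08}, through a result of Guruswami \cite[Thm.~7 and Sec.~3]{Gur}. Consider the code with folding parameter $f$, length $n'$ and rate $r$, over a field $\F_q$ with $q>fn'$. Its distance exceeds $(1-r)n'$. For $1\le s\le f$, all codewords that meet lists of size $\ell$ in a fraction of positions greater than
\begin{equation}\label{eq:frs}
\frac{\ell}{s+1}+\frac{s}{s+1}\cdot\frac{fr}{f-s+1}
\end{equation}
lie in an affine subspace of the code of dimension less than $s$ over $\F_q$. The subspace is found by solving two linear systems, which takes $O(n'^3)$ field operations for fixed $\ell,f,s$.

Codes similar to those of the next lemma are known \cite{KRRSS,FRW}. We give a proof because we also need binary linearity, fast encoding, and a common length for all rates.

\begin{lemma}\label{lem:outer}
Fix $\ell\ge1$ and $\eps,\tau\in(0,1)$. There are a constant $L$ and infinitely many pairs $(m,b)$, with $b=\Theta(\sqrt{\log m})$, for which the following holds. For every $\alpha\in[0,1]$ there is an $(\alpha,\ell,L)$-list recoverable code in $(\F_2^b)^m$ of rate at least $1-\alpha-\eps$. It can be encoded and list recovered in time $O(m^{1+\tau})$.
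\end{lemma}
\begin{IEEEproof}
The zero code suffices if $\alpha\ge1-\eps$, so assume $\alpha<1-\eps$. Put $t=\lceil3/\tau\rceil$ and $\gamma=\eps/(8t+8)$.

\emph{Step 1: constant lists at high rate.} Given a list size $\ell'$, choose $s$ and $f$ so that \eqref{eq:frs}, with $\ell'$ in place of $\ell$, is below $1-\gamma/2$ for $r\le1-\gamma$. Take the folded RS code of dimension $\lfloor(1-\gamma)fn'\rfloor$. We prune the affine subspace by a deterministic variant of the method of \cite{KRSW}.

No nonzero codeword is supported on $\gamma n'$ or fewer positions. We can therefore choose greedily $p=\lceil\gamma n'/s\rceil$ disjoint sets of at most $s$ positions, such that the symbols on any one set determine an element of the subspace. For each set, at most $\ell'^s$ elements meet all of its lists. A codeword that misses at most $\gamma n'/(2s)$ lists meets all the lists of at least $p/2$ sets. So the code is $(\gamma/(2s),\ell',2\ell'^s)$-list recoverable. Trying every set keeps the cost at $O(n'^3)$ field operations.

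\emph{Step 2: long codes at high rate.} Let $\ell_0$ be a constant, let $\nu$ be a large integer, and let $B_0=\Theta(\sqrt\nu)$. Concatenate $t+1$ codes from Step 1, of lengths $n_0=\nu$ (innermost) and $n_1=\dots=n_t=2^\nu$. Code $i$ has $B_i$-bit symbols and $B_{i+1}$-bit messages. Its input list size is $\ell_i$, and its output list size is $\ell_{i+1}$. If its folding parameter is $f_i$, we use the field of size $2^{\lfloor B_i/f_i\rfloor}$ and pad each symbol with zeros. These fields are large enough, since $B_0=\Theta(\sqrt\nu)$ and $B_i=\Omega(\nu^{3/2})$ for $i\ge1$.

For large $\nu$, each level has rate at least $1-2\gamma$. The concatenation thus has length $m=\nu2^{t\nu}$ and rate at least $1-\eps/4$. Decode it from the inside out. By Markov's inequality at each level, it is $(\eta,\ell_0,L)$-list recoverable, where $\eta$ is the product of the $t+1$ radii and $L=\ell_{t+1}$. Both $\eta$ and $L$ depend only on $\ell_0,\eps,\tau$.

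Level $i$ contains at most $mB_0/(n_iB_i)$ words. With fast arithmetic, one of its field operations costs $B_i(\log m)^{O(1)}$. Encoding and list recovery therefore take time $m^{1+2/t+o(1)}=O(m^{1+\tau})$.

\emph{Step 3: a short code of full radius.} Put $\alpha'=\alpha+\eps/4$, $\lambda=\lceil8\ell/\eps\rceil$ and $\ell_0=2^\lambda$. Take $\eta$ and $L$ from Step 2, and take $d$ from Lemma~\ref{lem:graph} for $(\eps/4,\eta)$. Set
\[
a=\lceil\sqrt\nu\,\rceil,\qquad b=da,\qquad B_0=\lfloor(1-\alpha-\eps/2)b\rfloor .
\]
Consider a uniformly random linear map $\F_2^{B_0}\to(\F_2^a)^d$. A uniform word misses at most $\alpha'd$ given lists with probability at most $(2\ell)^d2^{-(1-\alpha')b}$. There are at most $2^{\ell b}$ systems of lists of size $\ell$. The probability that some system admits $\lambda$ linearly independent messages is therefore at most
\[
2^{\ell b}\bigl((2\ell)^d2^{-\eps b/4}\bigr)^\lambda=o(1).
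\]
The map is also injective with probability $1-o(1)$. Hence some such map defines an $(\alpha',\ell,\ell_0)$-list recoverable code. Exhaustive search decodes it in time $2^{O(b)}=m^{o(1)}$.

\emph{Step 4: interleaving.} Place the symbols of a codeword from Step 2 on the left vertices of the graph. Encode each by the short code and send the $d$ pieces along the edges. Each right vertex collects one $b$-bit symbol. The rate is at least $1-\alpha-\eps$ for large $\nu$.

Lists on the right vertices induce lists on the edges. If a codeword misses at most $\alpha m$ right lists, then all but $\eta m$ left vertices see at most $\alpha'd$ misses. Decoding the short codes and then the long code recovers it among at most $L$ candidates.
\end{IEEEproof}

\subsection{Outer codes in syndrome form}

Near capacity we need symbols of constant size. In that case we leave the layers unconstrained and send their syndromes separately. Part (a) below is the expander code of Sipser and Spielman \cite{SS}, and part (b) is a syndrome version of the codes in \cite{GI05}. The \emph{damage} of a received symbol is $0$ if it is correct, $1$ if it is erased, and $2$ if it is wrong.

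\begin{lemma}\label{lem:synd}
(a) There is an absolute constant $c_0$ such that, for $0<\beta\le1/2$ and large $m$, some linear map on $\F_2^m$ with at most $c_0\beta\log(1/\beta)m$ output bits determines every vector of weight at most $\beta m$.

(b) Let $\eps\in(0,1)$ and $\alpha>0$. For $b\ge b_0(\eps)$ and large $m$, there is a linear map on $(\F_2^b)^m$ with at most $(\alpha+\eps)bm$ output bits such that a word can be recovered from its image and any copy of total damage at most $\alpha m$.

In both parts, evaluating the map and recovering the word take time $O(m)$.
\end{lemma}
\begin{IEEEproof}
(a) Join each bit to $D=4+\lceil\log(1/\beta)\rceil$ distinct random parity checks out of $M=\lceil768D\beta m\rceil$. If a set of $s$ bits has at most $3Ds/4$ neighbors, then at least $Ds/4$ of its choices repeat an earlier check. For $s\le3\beta m$, the probability that this happens for some set of size $s$ is at most
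\[
\Bigl[\frac{em}{s}\,2^D\Bigl(\frac{Ds}{M}\Bigr)^{D/4}\Bigr]^s\le\Bigl(\frac{2^{-D}}{\beta}\Bigr)^s\le16^{-s}.
\]
So some graph has no such set. Split its checks into checks of degree at most $\lceil Dm/M\rceil$. This preserves expansion and leaves at most $2M$ checks. With this expansion, the bit-flipping algorithm of \cite{SS} recovers any vector of weight at most $\beta m$ from its syndrome in linear time.

(b) If $\alpha\ge1-\eps$, use the identity map. Otherwise choose $\eta\le1/2$ with $c_0\eta\log(1/\eta)\le\eps/4$, and take the graph of Lemma~\ref{lem:graph} for $(\eps/4,\eta)$. Write each symbol as $d$ elements of $\F_{2^a}$, where $a=\lceil b/d\rceil$, and place them on the edges of its right vertex. At each left vertex, record the syndrome for an RS code of length $d$ with $\lceil(\alpha+\eps/4)d\rceil$ checks. Also record the image of all $dam$ bits under the map of (a) with $\beta=\eta$. The total length is at most $(\alpha+\eps/2+1/d)dam\le(\alpha+\eps)bm$ for large $b$.

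All but $\eta m$ left vertices see total damage at most $(\alpha+\eps/4)d$, and errors-and-erasures decoding repairs their words. Fill in the other words arbitrarily. At most a fraction $\eta$ of the bits are now wrong, and part (a) corrects them.
\end{IEEEproof}

The syndromes are carried by an \emph{auxiliary code}. For each $r<C$ there is $c_r>0$ such that, for large $Q$, a binary linear code of length at most $Q/r$ carries $Q$ bits with maximal error probability at most $e^{-c_rQ}$, and is encoded and decoded in linear time. This is Forney's concatenation with a fixed inner code and a linear-time outer code \cite{Spielman,GI05,WL}.

\section{Proposed decoding methods}
\label{sec:dec}

Each kind of outer code has its own successive decoder.

\subsection{Successive list decoding with a final ML decision}
\label{sec:listdec}

Let $k_j=jb$, $n=Tb$ and $N=mn$. Layer $j$ belongs to a code $\cO_j$. This is either $\{0\}$, in which case the layer is \emph{frozen}, or an $(\alpha_j,\ell,L)$-list recoverable code from Lemma~\ref{lem:outer}. Let $\cO=\cO_1\times\dots\times\cO_T$ have binary dimension $k'$.

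A message $a\in\F_2^k$, with $k<k'$, is precoded as $(a,Ha)$ and then encoded in $\cO$. Here $H$ is a uniformly random $(k'-k)\times k$ Toeplitz matrix, independent of the $G_i$. Since $Ha$ is uniform for $a\ne0$, each nonzero word of $\cO$ is used with probability at most $2^{k-k'}$.

The decoder keeps a set of candidates for the layers decoded so far. For $j=T,\dots,1$, it extends each candidate by zero if layer $j$ is frozen, and otherwise as follows.
\begin{itemize}
\item In every block, find the remaining inputs of rank at most $\ell$. There are at most $\ell$ of them. List their layer-$j$ symbols.
\item List recover $\cO_j$ from these lists, and extend the candidate by each word found.
\end{itemize}
At the end, the decoder discards the candidates that violate the precoder and outputs the most likely one left.

It is correct unless one of the following events occurs.
\begin{itemize}
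\item[(A)] For some unfrozen layer $j$, given the true higher layers, the true remaining input has rank above $\ell$ in more than $\alpha_jm$ blocks.
\item[(B)] Another message has a codeword at least as likely as the transmitted one.
\end{itemize}
For a fixed code, the probabilities of (A) and (B) do not depend on the message, by linearity and symmetry.

There are never more than $L^T$ candidates. For fixed $T$, exhaustive search in a block costs $2^{O(n)}=m^{o(1)}$. Multiplication by $H$ costs $N(\log N)^{O(1)}$. Hence encoding and decoding take time $O(N^{1+\tau})$.

\subsection{Successive errors-and-erasures decoding}
\label{sec:erasedec}

Here the message consists of all $mk_T$ input bits. Each layer is declared either \emph{central} or \emph{tail}. A central layer has one syndrome, from Lemma~\ref{lem:synd}(b). A tail layer has one syndrome from Lemma~\ref{lem:synd}(a) for each bit position of its symbols. The syndromes are encoded together by the auxiliary code and appended to the $m$ blocks. The resulting code is linear.

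The decoder first recovers the syndromes. It then treats the layers $j=T,\dots,1$ in turn.
\begin{itemize}
\item For a central layer, each block looks for a remaining input whose codeword has information density above $k_j+n^{1/4}$. If there is exactly one, the block reports its layer-$j$ symbol. Otherwise it reports an erasure.
\item For a tail layer, each block reports the layer-$j$ symbol of a most likely remaining input.
\item The reports are corrected with the syndromes of the layer.
\end{itemize}
For fixed $n$, encoding and decoding take linear time.

\section{Theoretical performance limits}
\label{sec:limits}

We now choose the outer rates and bound the FEP of both decoders.

\subsection{A larger exponent at every rate}

For $E>0$, define
\begin{equation}\label{eq:Rstar}
R^*(E)=\inf_{0<w\le1}\Bigl[w\RG(E/w)+\int_w^1\Rsp(E/u)\,du\Bigr],
\end{equation}
and let $E^*(R)=\sup\{E:R^*(E)>R\}$. Lemma~\ref{lem:achieve} shows that this trade-off is achievable, and Lemma~\ref{lem:compare} compares it with the classical ones.

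\begin{lemma}\label{lem:achieve}
If $0<R<R^*(E)$, then the scheme of Section~\ref{sec:listdec} gives codes of arbitrarily large length $N$, rate at least $R$, and FEP at most $2^{-N(E-o(1))}$.
\end{lemma}
\begin{IEEEproof}
Write $R^*(E)=R+4\eta$, and put
\[
\phi(u)=\Rsp(E/u),\qquad K(w)=\int_0^w\phi(u)\,du,
\]
\[
g(w)=w\RG(E/w)=\sup_{\rho>0}\frac{w\Gamma(\rho)-E}{\rho}\ge0 .
\]
The function $\phi$ is continuous and nondecreasing, is less than $1$, and vanishes near $0$. By \eqref{eq:Rstar},
\begin{equation}\label{eq:slack}
R+K(w)-K(1)\le g(w)-4\eta\qquad(0<w\le1).
\end{equation}
Letting $w\to0$ shows that $K(1)\ge R+4\eta$.

\emph{Outer rates.} Fix $T$ and $\eps$ with $2/T+\eps\le\eta$. Freeze layer $j$ if $\phi(1)<(j+1)/T$. Otherwise, let $\alpha_j>0$ be the least $u$ with $\phi(u)\ge(j+1)/T$. Since $\Rsp(E/\alpha_j)>j/T$, there is $\rho_j>0$ with
\begin{equation}\label{eq:rhoj}
E_0(\rho_j)-\rho_j\,j/T\ge E/\alpha_j .
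\end{equation}
Let $\ell=2^\lambda$ for an integer $\lambda\ge\max_j\rho_j$. Take the codes $\cO_j$ from Lemma~\ref{lem:outer} and let $m\to\infty$. Then $n=Tb\to\infty$, so both $m$ and $n$ are $o(N)$.

The number of unfrozen $j$ with $\alpha_j\le u$ lies between $T\phi(u)-2$ and $T\phi(u)$. Integrating over $u\in(0,w]$ gives
\begin{equation}\label{eq:stair}
K(w)-\frac2T\le\frac1T\sum_{j\text{ unfrozen}}(w-\alpha_j)_+\le K(w).
\end{equation}
With $w=1$, this yields $k'\ge N(K(1)-\eta)$. We may therefore take $k=\lceil RN\rceil$.

\emph{Event (A).} Assume that the zero message is sent. By Lemma~\ref{lem:inner}(b) and \eqref{eq:rhoj}, the rank at layer $j$ exceeds $\ell$ in a given block with probability at most $2^{-nE/\alpha_j}$. The blocks have independent matrices and independent noise. A union bound over layers and sets of blocks shows that the ensemble average of $\Pr(\mathrm A)$ is at most $T2^m2^{-NE}$. With probability at least $1/2$ over the code,
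\begin{equation}\label{eq:A}
\Pr(\mathrm A)\le2T\,2^m2^{-NE}.
\end{equation}

\emph{Counting words by support.} The support of a word of $\cO$ is the set of blocks $i$ with $u_i\ne0$. Fix a nonempty set $S$ of $wm$ blocks. For an unfrozen $j$, choose $S'\subseteq S$ of size $\min\{|S|,\lfloor\alpha_jm\rfloor\}$. List recoverability, with every list equal to $\{0\}$, shows that at most $L$ words of $\cO_j$ vanish outside $S'$. By linearity, at most
\[
L\,2^{b|S\setminus S'|}\le L\,2^{b((w-\alpha_j)_+m+1)}
\]
words of $\cO_j$ vanish outside $S$. By \eqref{eq:stair}, at most $L^T2^n2^{NK(w)}$ words of $\cO$ have support $S$.

Let $M_S$ be the expected number of these words that the precoder uses. For large $N$, uniformly in $S$, \eqref{eq:slack} gives
\[
M_S\le L^T2^n2^{NK(w)+k-k'}\le2^{N(g(w)-2\eta)} .
\]
Choose $\rho>0$ with $(w\Gamma(\rho)-E)/\rho\ge g(w)-\eta$. Then
\begin{equation}\label{eq:MS}
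M_S\,2^{-Nw\Gamma(\rho)/\rho}\le2^{-N(E/\rho+\eta)} .
\end{equation}
Since $\Gamma(\rho)\le\rho$ and $g(w)-\eta\ge-1$, we also have $\rho\ge E/2$.

\emph{Event (B).} For a fixed code, let $P_S$ be the probability that some used word of support $S$ has a codeword at least as likely as zero. Over the ensemble, the codeword of a fixed word of support $S$ is uniform on the $Nw$ coordinates of $S$, zero elsewhere, and independent of $H$.

Suppose first that $\rho\le1$. Write $Y_S$ for the outputs in the blocks of $S$. By Lemma~\ref{lem:inner}(a) and \eqref{eq:MS},
\begin{align*}
\Ex P_S&\le\Ex\min\{1,M_S\pi(Y_S)\}\\
&\le M_S^\rho\,2^{-NwE_0(\rho)}\le2^{-N(E+\rho\eta)} .
\end{align*}
Hence $P_S>2^{-NE}$ with probability at most $2^{-N\eta E/2}$.

Suppose next that $\rho>1$. The Bhattacharyya bound gives $P_S\le\sum Z^{{\rm wt}(x)}$, where $x$ runs over the codewords of the used words of support $S$. Thus $P_S^{1/\rho}\le\sum Z^{{\rm wt}(x)/\rho}$, and \eqref{eq:MS} gives
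\[
\Ex P_S^{1/\rho}\le M_S\Bigl(\frac{1+Z^{1/\rho}}2\Bigr)^{Nw}\le2^{-N(E/\rho+\eta)} .
\]
Hence $P_S>2^{-NE}$ with probability at most $2^{-N\eta}$.

There are fewer than $2^m=2^{o(N)}$ sets $S$. With probability $1-o(1)$, all of them have $P_S\le2^{-NE}$, and then $\Pr(\mathrm B)\le2^m2^{-NE}$. Some code satisfies both this bound and \eqref{eq:A}. Its encoder is injective because $\Pr(\mathrm B)<1$, and its FEP is at most $(2T+1)2^m2^{-NE}$.
\end{IEEEproof}

\begin{lemma}\label{lem:compare}
The function $R^*$ is continuous, and
\[
\RBZ(E)<R^*(E)\le\RG(E)\qquad(0<E<E_\infty).
\]
With $\rho_*=E_\infty/\Rsp(E_\infty)$, we have $R^*(E)=\RG(E)$ for $\Gamma(\rho_*)\le E<E_\infty$.
\end{lemma}
\begin{IEEEproof}
Let $w_0=E/E_\infty$. The first term in \eqref{eq:Rstar} vanishes for $w\le w_0$. The bracket therefore extends to a continuous function of $(w,E)\in[0,1]\times(0,\infty)$. This proves continuity and shows that the infimum is attained at some $w\in[w_0,1]$. Taking $w=1$ gives $R^*\le\RG$.

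By \eqref{eq:BZ}, the bracket exceeds $\RBZ(E)$ by
\begin{multline*}
\int_0^w[\RG(E/w)-\RG(E/u)]\,du\\
+\int_w^1[\Rsp(E/u)-\RG(E/u)]\,du .
\end{multline*}
Both integrands are nonnegative. If $w>w_0$, the first is positive for $u\le w_0$. If $w=w_0$, the second is positive near $u=w_0$, because $\Rsp(E_\infty)>0=\RG(E_\infty)$. So $R^*(E)>\RBZ(E)$.

Now let $\Gamma(\rho_*)\le E<E_\infty$. Since $\RG(E)>0$, the supremum defining it is attained at some $\rho$ with $\Gamma(\rho)>E$. Thus $\rho\ge\rho_*$. For $w\in[w_0,1]$, using the same $\rho$ to bound $\RG(E/w)$ from below gives
\begin{align*}
\RG(E)-w\RG(E/w)&\le(1-w)\Gamma(\rho)/\rho\\
&\le(1-w)\Rsp(E_\infty)\\
&\le\int_w^1\Rsp(E/u)\,du .
\end{align*}
Hence $R^*(E)\ge\RG(E)$.
\end{IEEEproof}

\begin{theorem}\label{thm:all}
Let $0<R<C$, $0<E<E^*(R)$ and $\tau>0$. There are binary linear codes of arbitrarily large length $N$ and rate at least $R$ that are encoded and decoded in time $O(N^{1+\tau})$, with FEP at most $2^{-NE}$. Furthermore:
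\begin{itemize}
\item[(i)] $E^*(R)>\EBZ(R)$ for all $0<R<C$;
\item[(ii)] $E^*(R)=\EG(R)$ for all $0<R<R_*$, where $R_*=\RG(\Gamma(\rho_*))>0$.
\end{itemize}
\end{theorem}
\begin{IEEEproof}
Choose $E'>E$ with $R^*(E')>R$, and apply Lemma~\ref{lem:achieve} to $E'$. The running time was bounded in Section~\ref{sec:listdec}.

By Lemma~\ref{lem:compare}, $R^*(\EBZ(R))>R$, and continuity gives (i). For (ii), $R_*$ is positive because $\Gamma(\rho_*)<E_\infty$. If $R<R_*$, then $\EG(R)>\Gamma(\rho_*)$, and $R^*(e)=\RG(e)>R$ for every $e\in[\Gamma(\rho_*),\EG(R))$. So $E^*(R)\ge\EG(R)$. The reverse inequality follows from $R^*\le\RG$.
\end{IEEEproof}

Letting $R$ tend to $C$ slowly gives capacity-achieving codes with FEP $2^{-N^{1-o(1)}}$, which recovers the decay rate of \cite{MELK}.

\subsection{A larger constant near capacity}

The gain in Theorem~\ref{thm:all} is of lower order as $R\to C$, since $\Rsp$ and $\RG$ agree there. To improve the leading constant in \eqref{eq:quarter}, we keep the inner blocks short. Let $\Phi$ be the standard normal distribution function and, as in \cite{PU}, put
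\[
\mu=\int_{-\infty}^{\infty}\sqrt{\Phi(x)(1-\Phi(x))}\,dx\approx1.6147 ,
\]
so that $\mu^{-2}\approx0.3835$.

The inequality $\mu^{-2}>1/4$ needs no numerical integration. The quantity $4\Phi(x)(1-\Phi(x))$ is the standard Gaussian measure outside the square $[-|x|,|x|]^2$. It is at most the measure $e^{-x^2/2}$ outside the inscribed disc. Hence $\mu\le\sqrt\pi<2$.

\begin{theorem}\label{thm:cap}
For every $0<\kappa<\mu^{-2}$ there is $\delta_0>0$ with the following property. For each fixed $\delta\in(0,\delta_0)$, there are binary linear codes of arbitrarily large length $N$ and rate at least $C-\delta$ that are encoded and decoded in time $O(N)$, with FEP at most
\[
\exp\Bigl(-\kappa\,\frac{N\delta^2}{2V}\Bigr).
\]
\end{theorem}
\begin{IEEEproof}
We use the scheme of Section~\ref{sec:erasedec}. Fix $\mu'>\mu$ with $\kappa<\mu'^{-2}$. The parameters are chosen in the following order: a small $\theta\in(0,1)$, then a mesh $h$ and an auxiliary rate $r$, then a large $n$, and finally $m\to\infty$. Put $A=\theta^{-1/4}$ and $\sigma=\sqrt{nV}$.

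The cut points are $0$, the numbers
\[
\lfloor nC+x\sigma\rfloor,\qquad x=-A+h,\,-A+2h,\dots,A,
\]
where $2A/h$ is an integer, and the positive numbers among
\[
\lfloor nC-x\sigma\rfloor,\qquad x=A,\,2A,\,4A,\dots
\]
A layer is central if its upper cut point is of the first kind, and tail if it is of the second kind. We analyze each layer with the true syndromes and higher layers supplied, and we average over the matrices $G_i$. The blocks are then independent and identically distributed.

\emph{Central layers.} Consider the central layer with parameter $x$, and let $X$ be the damage of one block's report. By Lemma~\ref{lem:inner}(c), a wrong input passes the threshold with probability at most $2^{-n^{1/4}}$. By the central limit theorem, the true input fails it with probability tending to $\Phi(x)$ as $n\to\infty$. Since $0\le X\le2$, it follows that
\[
\Ex X\to\Phi(x),\qquad {\rm Var}\,X\to\Phi(x)(1-\Phi(x)).
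\]
By Bernstein's inequality, the total damage exceeds $m(\Ex X+\sqrt{2\theta\,{\rm Var}\,X}+\theta)$ with probability at most $e^{-\theta m}$. For large $n$, this threshold is at most $\alpha(x)m$, where
\[
\alpha(x)=\Phi(x)+\sqrt{2\theta\,\Phi(x)(1-\Phi(x))}+2\theta .
\]
The symbols of the layer have between $h\sigma-1$ and $h\sigma+1$ bits. For large $n$ we may use Lemma~\ref{lem:synd}(b) with $\alpha=\alpha(x)$ and $\eps=\theta$. The layer then fails with probability at most $e^{-\theta m}$.

Choose $h$ so that the Riemann sum of $\alpha$ on $[-A,A]$ is within $\theta$ of its integral. Since $\int_{-A}^A\Phi=A$, the central syndromes have, for large $n$, total length at most
\begin{equation}\label{eq:central}
\bigl(A+\mu\sqrt{2\theta}+6A\theta+2\theta\bigr)\sigma m .
\end{equation}

\emph{Tail layers.} Consider the tail layer with parameter $x\ge A$, and put $c=c_WV$. By Lemma~\ref{lem:inner}(b) with $\lambda=0$ and by \eqref{eq:quad}, the true remaining input has rank above $1$ with probability at most $p=e^{-cx^2}$. Let $\beta=2\theta/(cx^2)$. Since $1/\theta\le x^4$, for small $\theta$ and all $x\ge A$ we have $\beta\le1/2$ and
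\[
ep/\beta\le(ec/2)\,x^6e^{-cx^2}\le e^{-cx^2/2}.
\]
By the Chernoff bound, more than $\beta m$ blocks have rank above $1$ with probability at most $(ep/\beta)^{\beta m}\le e^{-\theta m}$. We use Lemma~\ref{lem:synd}(a) with this $\beta$.

The symbols of the layer have at most $x\sigma+1\le2x\sigma$ bits, and $\log(1/\beta)=O(\log x)$. The tail syndromes therefore have total length
\begin{equation}\label{eq:tail}
O\Bigl(\sum_{x=A,2A,4A,\dots}\frac{\log x}{x}\Bigr)\theta\sigma m\le\theta\sigma m
\end{equation}
for small $\theta$. The implied constant depends only on $W$.

\emph{Rate.} Put $s=A+\mu\sqrt{2\theta}+9\theta^{3/4}$. By \eqref{eq:central} and \eqref{eq:tail}, the syndromes can be padded to $Q=\lfloor s\sigma m\rfloor$ bits. Choose $r<C$ with $sC/r\le s+\theta^{3/4}$. The total length satisfies
\begin{equation}\label{eq:length}
mn\le N\le m(n+s\sigma/r),
\end{equation}
and the message has $mk_T\ge m(nC+A\sigma-1)$ bits. Therefore
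\[
CN-mk_T\le m\bigl[(\mu\sqrt{2\theta}+10\theta^{3/4})\sigma+1\bigr]\le m\mu'\sqrt{2\theta}\,\sigma
\]
for small $\theta$ and large $n$. The rate is thus at least $C-\delta_n$, where $\delta_n=\mu'\sqrt{2\theta V/n}$.

\emph{Error probability.} By symmetry, the probabilities of the layer events bounded above do not depend on the message. Fix matrices $G_i$ for which their sum is at most its average. The constant $c_r$ does not depend on $n$, so $c_rQ\ge\theta m$ for large $n$. Every message is then decoded wrongly with probability at most $(T+1)e^{-\theta m}$. In particular, the encoder is injective for large $m$. By \eqref{eq:length},
\[
\theta m=\frac{mn\,\delta_n^2}{2V\mu'^2}\ge\frac{1-O(n^{-1/2})}{\mu'^2}\cdot\frac{N\delta_n^2}{2V}.
\]
Given $\delta$, take the least $n$ with $\delta_n\le\delta$. As $\delta\to0$, we have $n\to\infty$ and $\delta_n/\delta\to1$. For small $\delta$, it follows that $\theta m\ge\kappa'N\delta^2/(2V)$ for some fixed $\kappa'>\kappa$. The factor $T+1$ does not depend on $m$ and is absorbed as $m\to\infty$.
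\end{IEEEproof}

\section{Numerical performance}
\label{sec:num}

Table~\ref{tab} compares the rates at which a given exponent is approached on the binary symmetric channel with crossover probability $0.01$. The entries are approximate evaluations of \eqref{eq:BZ}, \eqref{eq:Rstar} and $\RG$. They are not simulations, and no proof depends on them. At $E=0.5$, Theorem~\ref{thm:all} roughly doubles the Blokh--Zyablov rate. At $E=1$, it is already close to Gallager's rate.

\begin{table}[h]
\centering
\caption{Rates for a target exponent $E$ on the BSC$(0.01)$}
\label{tab}
\begin{tabular}{c|ccc}
$E$ & $\RBZ(E)$ & $R^*(E)$ & $\RG(E)$\\ \hline
$0.25$ & $0.23$ & $0.28$ & $0.49$\\
$0.50$ & $0.067$ & $0.13$ & $0.25$\\
$0.75$ & $0.014$ & $0.057$ & $0.093$\\
$1.00$ & $0.0007$ & $0.013$ & $0.014$
\end{tabular}
\end{table}

\section{Discussions and conclusion}
\label{sec:end}

Layered concatenation with interleaved outer codes exceeds the Blokh--Zyablov exponent at every rate on every nontrivial BMS channel, in almost linear time. It matches Gallager's exponent at low rates. Near capacity, it raises the attainable fraction of the optimal exponent from $1/4$ to any number below $\mu^{-2}\approx0.3835$, in linear time.

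The statement one would most like is that $\EG(R)$ can be approached efficiently at every rate. We have proved this for $R<R_*$, and have neither proved nor disproved it in general. Near capacity, a factor $\mu^2\approx2.61$ remains. In both of our analyses, each layer has its own safety margin, and a margin left unused by one layer cannot help another. A way of sharing these margins efficiently is a natural next goal.

The results are asymptotic. The codes are obtained by random choice, and the constants in the running times are large. In Theorem~\ref{thm:cap} the constant is exponential in $1/\delta^2$. Our bounds therefore do not replace those of \cite{WD} when the gap to capacity shrinks polynomially with $N$.

\end{document}
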